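\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness and maximality of subdiagonal algebras]
{Arveson's finiteness and maximality questions for subdiagonal algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite, $\sigma$-finite von Neumann algebras in which Arveson's finiteness question has an affirmative answer: they are the direct sums of an abelian algebra and matrix algebras. Each of the remaining ones contains a subdiagonal algebra which is not finite with respect to any conditional expectation. In a factor of type $\mathrm{II}_1$, every faithful normal state is the unique conditional expectation of some subdiagonal algebra with scalar diagonal. We also prove that every $\sigma$-weakly closed subdiagonal algebra of an arbitrary von Neumann algebra is maximal. This answers Arveson's maximality question in \emph{Amer. J. Math.} \textbf{89} (1967), 578--642.
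\end{abstract}

\maketitle

\section{Introduction}

Subdiagonal algebras were proposed by Arveson \cite{Arveson} as a common setting for bounded analytic functions and triangular operator algebras. Consider a von Neumann algebra $\mathcal M$ and a unital $\sigma$-weakly closed subalgebra $\mathfrak A$ with diagonal
\[
\mathfrak D=\mathfrak A\cap\mathfrak A^*.
\]
Given a faithful normal conditional expectation $\Phi$ of $\mathcal M$ onto $\mathfrak D$, one calls $\mathfrak A$ \emph{subdiagonal with respect to $\Phi$} provided that

(i) $\Phi(AB)=\Phi(A)\Phi(B)$ for all $A,B\in\mathfrak A$;

(ii) the $\sigma$-weak closure of $\mathfrak A+\mathfrak A^*$ is $\mathcal M$.

\noindent We then say that $\Phi$ is an \emph{expectation for} $\mathfrak A$. An algebra may have several expectations. Once $\Phi$ is fixed, we write
\[
\mathfrak A_0=\mathfrak A\cap\ker\Phi .
\]
This is an ideal of $\mathfrak A$, and $\mathfrak A=\mathfrak D+\mathfrak A_0$.

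The algebra $\mathfrak A$ is \emph{maximal} if it is the only subdiagonal algebra with respect to $\Phi$ that contains $\mathfrak A$. It is \emph{finite with respect to $\Phi$} if $\Phi$ preserves some faithful normal finite trace on $\mathcal M$. Arveson raised two questions in \cite{Arveson}. Must a subdiagonal algebra of a finite, $\sigma$-finite von Neumann algebra be finite? Must a subdiagonal algebra be maximal?

Finiteness was established by Kawamura and Tomiyama for a class of algebras defined by flows \cite[Proposition 2.7]{KT}, and by Ji for subdiagonal algebras of type $1$ \cite[Theorem 3.1]{Ji1}. Ji recently gave a negative answer to the first question \cite[Theorem 2.1]{Ji2}. He found a maximal subdiagonal algebra in the hyperfinite $\mathrm{II}_1$ factor with expectations $\Phi_r$, $0\leq r<1$, of which only $\Phi_0$ preserves the trace. That algebra is still finite with respect to $\Phi_0$. The example therefore leaves open whether finiteness can always be restored by changing the expectation, and in which von Neumann algebras it can fail.

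Exel \cite[Theorem 7]{Exel} proved that finite subdiagonal algebras are maximal, and Xu \cite[p.~138]{Xu} observed that the argument covers all subdiagonal algebras of finite von Neumann algebras. Ji, Ohwada and Saito \cite{JOS} treated $\mathcal B(\mathcal H)$. They also showed that a maximal subdiagonal algebra is invariant under the modular group of each $\Phi$-invariant faithful normal state. Xu \cite{Xu} proved the converse, and Labuschagne and Xu \cite{LX} extended this characterization to weights. To our knowledge, the second question has remained open in general.

In this note we settle both questions. Theorem \ref{tmax} says that every subdiagonal algebra is maximal, with no hypothesis on $\mathcal M$. Theorem \ref{tstate} identifies the faithful normal states that are expectations for algebras with scalar diagonal. As a consequence, every $\mathrm{II}_1$ factor contains a continuum of mutually nonconjugate maximal subdiagonal algebras that are not finite with respect to any expectation (Theorem \ref{tdiffuse}). Finally, Theorem \ref{tclass} shows that such an algebra exists in a finite, $\sigma$-finite $\mathcal M$ unless $\mathcal M$ is a direct sum of an abelian algebra and matrix algebras. In that exceptional case the finiteness question has an affirmative answer in its original form.

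We write $[\mathcal S]$ for the closed linear span of a set of vectors, and $\omega_\xi(X)=\langle X\xi,\xi\rangle$. Inner products are linear in the first variable. A von Neumann algebra is \emph{diffuse} if it has no minimal projection. The modular group of a faithful normal state $\varphi$ is $\sigma^\varphi$, and its fixed point algebra is the centralizer $\mathcal M_\varphi$. For modular theory we refer to \cite{Takesaki}.

\section{Maximality}

Let $\mathcal M$ be any von Neumann algebra, and let $\mathfrak A\subseteq\mathcal M$ be subdiagonal with respect to $\Phi$. Put
\begin{equation}\label{eB}
\mathfrak B=\{X\in\mathcal M:\Phi(AX)=\Phi(XA)=0\text{ for all }A\in\mathfrak A_0\}.
\end{equation}
By (i), $\mathfrak B$ contains every subdiagonal algebra with respect to $\Phi$ that contains $\mathfrak A$. We shall prove that $\mathfrak B=\mathfrak A$. The plan of comparing invariant subspaces goes back to Exel \cite{Exel}. The new step is the following statement about functionals, which needs no trace.

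Let $\varphi$ be a normal positive functional with $\varphi\circ\Phi=\varphi$. Let $\psi$ be a normal hermitian functional on $\mathcal M$, and let $\theta$ be a linear functional such that, for some constant $c$,
\begin{equation}\label{ebound}
|\theta(X)|\leq c\,\varphi(XX^*)^{1/2},\qquad X\in\mathcal M.
\end{equation}
We claim that
\begin{equation}\label{eclaim}
\psi=\theta\text{ on }\mathfrak A
\quad\Longrightarrow\quad
\psi=\theta\text{ on }\mathfrak B.
\end{equation}

To see this, let $\pi$ be the GNS representation of $\varphi$, with cyclic vector $\Omega$, and set
\[
\mathcal H_+=[\pi(\mathfrak A_0)\Omega],\qquad
\mathcal H_-=[\pi(\mathfrak A_0)^*\Omega].
\]
For $X\in\mathfrak B$ and $A\in\mathfrak A_0$ we have $\varphi(AX)=\varphi(XA)=0$. Hence
\begin{equation}\label{eorth}
\pi(X)\Omega\perp\mathcal H_-,\qquad
\pi(X)^*\Omega\perp\mathcal H_+,\qquad X\in\mathfrak B.
\end{equation}
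By \eqref{ebound} and the Riesz representation theorem, there is a vector $\zeta$ with
\[
\theta(X)=\langle\zeta,\pi(X)^*\Omega\rangle,\qquad X\in\mathcal M.
\]
Let $\zeta_\pm$ be the orthogonal projections of $\zeta$ onto $\mathcal H_\pm$, and define a normal linear functional by
\begin{equation}\label{erho}
\rho(X)=\langle\zeta-\zeta_+,\pi(X)^*\Omega\rangle
+\langle\pi(X)\Omega,\zeta_-\rangle,\qquad X\in\mathcal M.
\end{equation}
It follows from \eqref{eorth} that $\rho=\theta$ on $\mathfrak B$. Suppose now that $\psi=\theta$ on $\mathfrak A$. Then $\rho=\psi$ on $\mathfrak A$. For $A\in\mathfrak A_0$ we have $\pi(A)\Omega\in\mathcal H_+$ and $\pi(A)^*\Omega\in\mathcal H_-$, so
\[
\rho(A^*)=\langle\pi(A)^*\Omega,\zeta\rangle
=\overline{\theta(A)}=\overline{\psi(A)}=\psi(A^*).
\]
Thus the normal functionals $\rho$ and $\psi$ agree on $\mathfrak A+\mathfrak A_0^*=\mathfrak A+\mathfrak A^*$. By (ii) they agree on $\mathcal M$. In particular $\psi=\rho=\theta$ on $\mathfrak B$, which proves \eqref{eclaim}.

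Next, replace $\mathcal M$ by its countably infinite ampliation, acting on a Hilbert space $\mathcal K$. Every normal functional on $\mathcal M$ then has the form $X\mapsto\langle X\xi,\eta\rangle$, and every positive one has the form $\omega_\xi$. Put
\[
\mathcal V=\{\xi\in\mathcal K:\omega_\xi\leq\varphi
\text{ for some }\varphi\in\mathcal M_*^+\text{ with }\varphi\circ\Phi=\varphi\}.
\]
The inequalities
\[
\omega_{\xi+\eta}\leq2\omega_\xi+2\omega_\eta,\qquad
\omega_{T\xi}\leq\|T\|^2\omega_\xi\quad(T\in\mathcal M')
\]
show that $\mathcal V$ is an $\mathcal M'$-invariant linear subspace. So the projection $E$ onto $[\mathcal V]$ belongs to $\mathcal M$. If $\nu$ is a normal state on $\mathfrak D$, then $\nu\circ\Phi=\omega_\xi$ for some $\xi$. This $\xi$ lies in $\mathcal V$, whence $\nu(\Phi(I-E))=0$. Since $\nu$ is arbitrary and $\Phi$ is faithful, $E=I$. Thus $\mathcal V$ is dense in $\mathcal K$.

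Let $P$ be the projection onto a closed $\mathfrak A$-invariant subspace of $\mathcal K$. Fix $\xi\in\mathcal V$, choose $\varphi\geq\omega_\xi$ as in the definition of $\mathcal V$, and put
\[
\psi(X)=\langle XP\xi,P\xi\rangle,\qquad
\theta(X)=\langle XP\xi,\xi\rangle .
\]
The functional $\psi$ is normal and positive, and
\[
|\theta(X)|\leq\|\xi\|\,\|X^*\xi\|\leq\|\xi\|\,\varphi(XX^*)^{1/2}.
\]
Moreover $\psi=\theta$ on $\mathfrak A$, because $AP=PAP$ for $A\in\mathfrak A$. Therefore \eqref{eclaim} gives
\[
\langle(I-P)XP\xi,\xi\rangle=0,\qquad X\in\mathfrak B,\ \xi\in\mathcal V.
\]
As $\mathcal V$ is dense, polarization yields
\begin{equation}\label{elat}
(I-P)XP=0,\qquad X\in\mathfrak B.
\end{equation}

Finally, suppose that a normal functional $X\mapsto\langle X\xi,\eta\rangle$ annihilates $\mathfrak A$. The $\mathfrak A$-invariant subspace $[\mathfrak A\xi]$ contains $\xi$ and is orthogonal to $\eta$. By \eqref{elat} it is invariant under $\mathfrak B$, so the functional annihilates $\mathfrak B$ as well. Since $\mathfrak A$ is $\sigma$-weakly closed, the Hahn--Banach theorem gives $\mathfrak B\subseteq\mathfrak A$. We have proved the following.

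\begin{theorem}\label{tmax}
Let $\mathfrak A$ be a subdiagonal algebra of an arbitrary von Neumann algebra $\mathcal M$ with respect to $\Phi$. Then
\[
\mathfrak A=\{X\in\mathcal M:\Phi(AX)=\Phi(XA)=0\text{ for all }A\in\mathfrak A_0\}.
\]
In particular, $\mathfrak A$ is maximal.
\end{theorem}

Arveson's maximality question thus has an affirmative answer.

\section{Centralizers and atoms}

We now derive the restrictions that will make our counterexamples sharp. Assume that $\mathcal M$ is $\sigma$-finite and that $\mathfrak A$ is subdiagonal with respect to $\Phi$. Fix a faithful normal state $\varphi$ with $\varphi\circ\Phi=\varphi$, and let $\mathcal M$ act on the GNS space $\mathcal H$ of $\varphi$. With the notation of Section 2, (ii) and \eqref{eorth} give
\begin{equation}\label{edec}
\mathcal H=\mathcal H_+\oplus[\mathfrak D\Omega]\oplus\mathcal H_- .
\end{equation}
Since $\mathfrak A_0$ is a $\mathfrak D$-bimodule and $\varphi$ is faithful, Theorem \ref{tmax} can be written as
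\begin{equation}\label{echar}
\mathfrak A=\{X\in\mathcal M:X\Omega\perp\mathcal H_-,\ X^*\Omega\perp\mathcal H_+\}.
\end{equation}

We first recall from \cite{JOS} why such an algebra is invariant under $\sigma^\varphi$. Let $S$ be the closure of $X\Omega\mapsto X^*\Omega$, let $\Delta=S^*S$, and let $P_\pm$ be the projections onto $\mathcal H_\pm$. The subspace $\mathfrak A+\mathfrak A^*$ is $\sigma$-strongly$^*$ dense, so $(\mathfrak A+\mathfrak A^*)\Omega$ is a core for $S$. This core is invariant under $P_\pm$, and on it $SP_\pm=P_\mp S$. Hence $P_\mp S\subseteq SP_\pm$ and, on taking adjoints, $P_\pm S^*\subseteq S^*P_\mp$. Thus $P_\pm$ commute with $\Delta^{it}$, and \eqref{echar} shows that $\sigma_t^\varphi(\mathfrak A)=\mathfrak A$.

Let $\mathcal E$ be the $\varphi$-preserving conditional expectation onto $\mathcal M_\varphi$. By the mean ergodic theorem, $\mathcal E(X)$ is a $\sigma$-weak limit of averages of the operators $\sigma_t^\varphi(X)$. So $\mathcal E(\mathfrak A)=\mathfrak A\cap\mathcal M_\varphi$. Applying $\mathcal E$ to (ii), we see that this algebra and its adjoint span a $\sigma$-weakly dense subspace of $\mathcal M_\varphi$; the same averaging is used in \cite{Xu}. Also $\Phi$ commutes with $\sigma^\varphi$, so it maps $\mathcal M_\varphi$ onto $\mathfrak D\cap\mathcal M_\varphi$. Consequently,
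\begin{equation}\label{ecent}
\mathfrak A\cap\mathcal M_\varphi\text{ is subdiagonal in }\mathcal M_\varphi
\text{ with respect to }\Phi|_{\mathcal M_\varphi}.
\end{equation}

We turn to atoms. If $\zeta\in\mathcal H$ and $\zeta\perp\mathfrak A_0\zeta$, then $\omega_\zeta$ and $\omega_\zeta\circ\Phi$ agree on $\mathfrak A_0+\mathfrak D+\mathfrak A_0^*$, and hence on $\mathcal M$. For $Y\in\mathcal M_+$ it follows that
\begin{equation}\label{ewand}
\zeta\perp\mathfrak A_0\zeta\ \text{ and }\ Y\zeta=0
\quad\Longrightarrow\quad\Phi(Y)\zeta=0.
\end{equation}
Let $Z$ be a central projection of $\mathcal M$ with $\dim Z\mathcal M<\infty$, and put $D=\Phi(Z)$. The space $Z\mathcal H$ is finite dimensional, so
\[
(I-Z)\mathcal H_+=(\mathcal H_++Z\mathcal H)\cap(I-Z)\mathcal H
\]
is closed. We may therefore choose $g\in\mathcal H_+$ such that
\[
\zeta_1=(I-Z)(\Omega-g)\perp(I-Z)\mathcal H_+ .
\]
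Now $\mathfrak A_0\zeta_1\subseteq(I-Z)\mathcal H_+$ and $Z\zeta_1=0$, so \eqref{ewand} gives $D\zeta_1=0$. This means that $D(\Omega-g)\in Z\mathcal H$. Subtract from this vector its projection onto $Z\mathcal H\cap\mathcal H_+$. We obtain
\[
\zeta_2\in Z\mathcal H\cap(D\Omega+\mathcal H_+),\qquad
\zeta_2\perp Z\mathcal H\cap\mathcal H_+ .
\]
Since $\mathfrak A_0\zeta_2\subseteq Z\mathcal H\cap\mathcal H_+$ and $(I-Z)\zeta_2=0$, a second use of \eqref{ewand} gives $(I-D)\zeta_2=0$. Hence $(I-D)D\Omega\in\mathcal H_+$, and \eqref{edec} forces $D=D^2$. Then $\Phi((Z-D)^2)=D-D^2=0$, and so $Z=D$. Thus
\begin{equation}\label{eatom}
Z\text{ a central projection},\ \dim Z\mathcal M<\infty
\quad\Longrightarrow\quad Z\in\mathfrak D.
\end{equation}

We apply \eqref{eatom} to the algebra in \eqref{ecent} in two cases. Suppose first that $\mathcal M=M_n(\mathbb C)$ and $\varphi=\operatorname{Tr}(H\,\cdot)$. The spectral projections of $H$ are central in $\mathcal M_\varphi=\{H\}'$, so $H\in\mathfrak D$. Therefore
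\[
\operatorname{Tr}(\Phi(X))=\varphi(H^{-1}\Phi(X))=\varphi(H^{-1}X)=\operatorname{Tr}(X).
\]
This also follows from the description of the subdiagonal algebras of $\mathcal B(\mathcal H)$ in \cite{JOS}.

Suppose next that $\mathfrak D=\mathbb CI$ and that $\mathcal M_\varphi$ has a minimal projection. Let $Z$ be its central support in $\mathcal M_\varphi$. As $\varphi$ is a faithful finite trace on $\mathcal M_\varphi$, the type I factor $Z\mathcal M_\varphi$ is finite dimensional. Hence $Z\in\mathbb CI$, so $\mathcal M_\varphi\cong M_n(\mathbb C)$ and $\varphi$ is its normalized trace. All powers of an element of $\mathfrak A_0\cap\mathcal M_\varphi$ have trace zero. This algebra thus consists of nilpotent matrices and can be put in strictly upper triangular form. Its dimension is at most $n(n-1)/2$, and \eqref{ecent} gives
\[
n^2\leq1+n(n-1),
\]
that is, $n=1$. We record these conclusions.

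\begin{proposition}\label{patom}
Let $\mathfrak A$ be a subdiagonal algebra of a $\sigma$-finite von Neumann algebra $\mathcal M$ with respect to $\Phi$.

{\rm(a)} Every central projection $Z$ of $\mathcal M$ with $\dim Z\mathcal M<\infty$ lies in $\mathfrak D$.

{\rm(b)} If $\mathcal M$ is a full matrix algebra, then $\Phi$ preserves the trace.

{\rm(c)} If $\Phi=\varphi(\cdot)I$ for a state $\varphi$, then $\mathcal M_\varphi$ is diffuse or equal to $\mathbb CI$.
\end{proposition}

\section{Algebras with a prescribed expectation}

Fix a faithful normal state $\varphi$ on a von Neumann algebra $\mathcal M$. We shall prove the converse of Proposition \ref{patom}(c) by shrinking the diagonal in stages.

Let $\mathfrak A_1$ be subdiagonal in $\mathcal M$ with diagonal $\mathcal N$ and expectation $\Phi_1$. Let $\mathfrak A_2$ be subdiagonal in $\mathcal N$ with expectation $\Phi_2$. Put
\begin{equation}\label{ecomp}
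\mathfrak A=\mathfrak A_2+(\mathfrak A_1)_0
=\{X\in\mathfrak A_1:\Phi_1(X)\in\mathfrak A_2\}.
\end{equation}
This is a unital $\sigma$-weakly closed algebra on which $\Phi_2\circ\Phi_1$ is multiplicative. Its diagonal lies in $\mathcal N$ and hence equals that of $\mathfrak A_2$. The $\sigma$-weak closure of $\mathfrak A+\mathfrak A^*$ contains $\mathcal N$, $(\mathfrak A_1)_0$ and $(\mathfrak A_1)_0^*$. So $\mathfrak A$ is subdiagonal with respect to $\Phi_2\circ\Phi_1$.

Ji's example \cite{Ji2} has the form \eqref{ecomp}, with $\mathfrak A_2$ a copy of $H^\infty(\mathbb T)$, and we take from it the idea of placing the nontracial behavior in a commutative last stage. Our last stage will be an algebra that admits only one expectation.

For von Neumann subalgebras $\mathcal N\subseteq\mathcal L$ of $\mathcal M$, write $\mathcal L\to\mathcal N$ if $\mathcal L$ has a subdiagonal algebra with diagonal $\mathcal N$ and a $\varphi$-preserving expectation. By \eqref{ecomp}, this relation is transitive.

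We use the following theorem of Kawamura and Tomiyama \cite{KT} and of Loebl and Muhly \cite[Theorem 3.15]{LM}. If a $\sigma$-weakly continuous flow on $\mathcal M$ preserves $\varphi$, then the elements with nonnegative spectrum form a subdiagonal algebra with respect to the $\varphi$-preserving conditional expectation onto the fixed point algebra. For the flow $\sigma^\varphi$ it gives
\begin{equation}\label{es1}
\mathcal M\to\mathcal M_\varphi .
\end{equation}
If $\mathcal M_\varphi=\mathbb CI$, this already produces an algebra with expectation $\varphi(\cdot)I$. From now on we assume that $\mathcal M_\varphi$ is diffuse.

Choose a maximal abelian $*$-subalgebra $\mathcal C$ of $\mathcal M_\varphi$. It is diffuse, since a minimal projection of $\mathcal C$ would be minimal in $\mathcal M_\varphi$. We show that
\begin{equation}\label{es2}
\mathcal M_\varphi\to\mathcal C.
\end{equation}
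Let $\mathcal F$ be the set of subdiagonal algebras of $\mathcal M_\varphi$ which have a $\varphi$-preserving expectation and whose diagonal contains $\mathcal C$. That expectation is determined by the diagonal, and $\mathcal M_\varphi\in\mathcal F$. Order $\mathcal F$ by
\[
\mathfrak S\leq\mathfrak T
\quad\Longleftrightarrow\quad
\mathfrak S\subseteq\mathfrak T\ \text{ and }\ \mathfrak S_0\supseteq\mathfrak T_0 .
\]
Let $(\mathfrak S_i)$ be a chain, directed downwards, with diagonals $\mathcal N_i$ and expectations $\Psi_i$. The algebra $\mathfrak S=\bigcap_i\mathfrak S_i$ has diagonal $\mathcal N=\bigcap_i\mathcal N_i$. Since $\varphi$ is a trace on $\mathcal M_\varphi$, there is a $\varphi$-preserving conditional expectation $\Psi$ onto $\mathcal N$. By reverse martingale convergence, the bounded net $\Psi_i(X)$ converges strongly to $\Psi(X)$ for every $X\in\mathcal M_\varphi$. Hence $\Psi$ is multiplicative on $\mathfrak S$. The definition of the order and the identity $\Psi\circ\Psi_i=\Psi$ give $(\mathfrak S_i)_0\subseteq\mathfrak S\cap\ker\Psi$. The element $X-\Psi_i(X)$ lies in the $\sigma$-weak closure of $(\mathfrak S_i)_0+(\mathfrak S_i)_0^*$. Passing to the limit, we find that $X-\Psi(X)$, and hence $X$, lies in the $\sigma$-weak closure of $\mathfrak S+\mathfrak S^*$. So $\mathfrak S$ belongs to $\mathcal F$ and is a lower bound of the chain.

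By Zorn's lemma, $\mathcal F$ has a minimal element. Let $\mathcal N$ now denote its diagonal, and let $E\in\mathcal C$ be a projection. The algebra
\[
\{X\in\mathcal N:(I-E)XE=0\}
\]
is subdiagonal in $\mathcal N$ with respect to the $\varphi$-preserving expectation $X\mapsto EXE+(I-E)X(I-E)$. Its diagonal $\{E\}'\cap\mathcal N$ contains $\mathcal C$. Formula \eqref{ecomp} now produces a member of $\mathcal F$ with this diagonal, lying below the minimal element. Thus $E$ commutes with $\mathcal N$. It follows that $\mathcal N\subseteq\mathcal C'\cap\mathcal M_\varphi=\mathcal C$, which proves \eqref{es2}.

The two remaining stages use the algebras of Helson and Lowdenslager \cite{HL}. Let $G$ be a compact abelian group with totally ordered dual, and let $\mathcal Z$ be $\mathbb C$ or $L^\infty(\mathbb T)$. Consider
\begin{equation}\label{eHL}
\overline{\operatorname{span}}^{\,\sigma\text{-weak}}
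\{f\otimes\chi:f\in\mathcal Z,\ \chi\in\widehat G,\ \chi\geq0\}
\subseteq\mathcal Z\,\overline\otimes\,L^\infty(G).
\end{equation}
Comparison of Fourier coefficients shows that its diagonal is $\mathcal Z$. Integration over $G$ is multiplicative on the spanning set, and hence on the whole algebra. Each character is nonnegative or the conjugate of a nonnegative one. So \eqref{eHL} is subdiagonal with respect to integration over $G$.

By Maharam's theorem \cite{Maharam}, the diffuse algebra $\mathcal C$ is a finite or countable direct sum of algebras $L^\infty(\mathbb T\times G_k)$, where each $G_k$ is a product of circles and $\varphi$ is a multiple of Haar measure on each summand. The groups $\widehat G_k$ are free abelian, so they can be totally ordered. A direct sum of algebras \eqref{eHL} therefore gives
\begin{equation}\label{es3}
\mathcal C\to\mathcal C_0,\qquad\text{where }\ \mathcal C_0=\bigoplus_kL^\infty(\mathbb T).
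\end{equation}
The algebra $\mathcal C_0$ is diffuse and abelian, with separable predual. We may thus identify it with $L^\infty(\mathbb T^2)$ in such a way that $\varphi$ becomes normalized Haar measure. Put
\[
\Gamma=\mathbb Z+\sqrt2\,\mathbb Z,\qquad
W_{n+m\sqrt2}(z,w)=z^nw^m,
\]
and let $\mathfrak A_2$ be the $\sigma$-weakly closed span of $\{W_\gamma:\gamma\in\Gamma,\ \gamma\geq0\}$. By \eqref{eHL}, it is subdiagonal in $\mathcal C_0$ with respect to $\varphi(\cdot)I$. By \eqref{es1}, \eqref{es2} and \eqref{es3}, there is a subdiagonal algebra $\mathfrak A_1$ of $\mathcal M$ with diagonal $\mathcal C_0$ and a $\varphi$-preserving expectation. Hence
\begin{equation}\label{eA}
\mathfrak A_\varphi=\mathfrak A_2+(\mathfrak A_1)_0
\end{equation}
is subdiagonal in $\mathcal M$ with respect to $\varphi(\cdot)I$.

It remains to determine its other expectations. Let $\omega$ be a nonzero $\sigma$-weakly continuous multiplicative linear functional on $\mathfrak A_\varphi$. Then $\omega(I)=\|\omega\|=1$. Given $\gamma>0$ in $\Gamma$, choose distinct points $\delta_j\in\Gamma\cap(0,\gamma)$, as we may because $\Gamma$ is dense in $\mathbb R$. The unitaries $W_{\delta_j}$ are orthonormal in $L^2(\mathbb T^2)$, so they tend $\sigma$-weakly to zero. Since
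\[
|\omega(W_\gamma)|=|\omega(W_{\delta_j})\,\omega(W_{\gamma-\delta_j})|
\leq|\omega(W_{\delta_j})|,
\]
we obtain $\omega(W_\gamma)=0$. Thus $\omega=\varphi$ on $\mathfrak A_2$. If $X\in(\mathfrak A_1)_0$, then $W_1^*X\in(\mathfrak A_1)_0$ as well, because $W_1^*$ lies in the diagonal of $\mathfrak A_1$. Hence
\[
\omega(X)=\omega(W_1)\,\omega(W_1^*X)=0=\varphi(X).
\]
So $\omega=\varphi$ on $\mathfrak A_\varphi$. Any expectation for $\mathfrak A_\varphi$ has the form $\psi(\cdot)I$, where $\psi$ is a normal state that is multiplicative on $\mathfrak A_\varphi$. Then $\psi=\varphi$ on $\mathfrak A_\varphi+\mathfrak A_\varphi^*$, and so on $\mathcal M$. Together with Proposition \ref{patom}(c), this proves the following theorem.

\begin{theorem}\label{tstate}
Let $\varphi$ be a faithful normal state on a von Neumann algebra $\mathcal M$. There is a subdiagonal algebra of $\mathcal M$ with respect to $\varphi(\cdot)I$ if and only if $\mathcal M_\varphi$ is diffuse or equal to $\mathbb CI$. When $\mathcal M_\varphi$ is diffuse, there is such an algebra $\mathfrak A_\varphi$ whose only $\sigma$-weakly continuous character is the restriction of $\varphi$, and whose only expectation is $\varphi(\cdot)I$.
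\end{theorem}

\section{Finiteness}

Let $\mathcal M$ be a diffuse von Neumann algebra with a faithful normal tracial state $\tau$, and let $\varphi=\tau(H\,\cdot)$ be any faithful normal state. Then
\[
\sigma_t^\varphi(X)=H^{it}XH^{-it},
\]
so the unitaries $H^{it}$ lie in the center of $\mathcal M_\varphi$. If $E$ were a minimal projection of $\mathcal M_\varphi$, we would have $H^{it}E\in\mathbb CE$ for all $t$. Then $E\mathcal ME\subseteq\mathcal M_\varphi$, and $E$ would be minimal in $\mathcal M$. Hence $\mathcal M_\varphi$ is diffuse and Theorem \ref{tstate} applies. A finite trace preserved by $\varphi(\cdot)I$ is a multiple of $\varphi$. Thus, if $\varphi$ is not tracial, the only expectation for $\mathfrak A_\varphi$ preserves no nonzero finite trace.

Suppose that an automorphism $\beta$ of $\mathcal M$ carries $\mathfrak A_\varphi$ onto $\mathfrak A_\psi$. Uniqueness of the expectation gives $\psi\circ\beta=\varphi$. If $\mathcal M$ is a factor, then $\beta$ preserves $\tau$, so the densities of $\varphi$ and $\psi$ have the same spectrum. For a projection $E$ of trace $1/2$, the densities
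\[
(1+t)E+(1-t)(I-E),\qquad0<t<1,
\]
define nontracial faithful normal states and have pairwise different spectra. With Theorem \ref{tmax}, we obtain the following.

\begin{theorem}\label{tdiffuse}
Let $\mathcal M$ be a diffuse, finite, $\sigma$-finite von Neumann algebra. For every nontracial faithful normal state $\varphi$, there is a maximal subdiagonal algebra of $\mathcal M$ with diagonal $\mathbb CI$ whose only expectation is $\varphi(\cdot)I$. This algebra is not finite with respect to any conditional expectation. Every factor of type $\mathrm{II}_1$ contains a continuum of such algebras, no two of which are conjugate by an automorphism.
\end{theorem}

In particular, each of the expectations $\Phi_r$, $0<r<1$, of \cite{Ji2} is the only expectation for some subdiagonal algebra. Theorem \ref{tdiffuse} also gives counterexamples in the type I algebra $M_2(L^\infty(\mathbb T))$.

Now let $\mathcal M$ be any finite, $\sigma$-finite von Neumann algebra. Its decomposition into atomic and diffuse parts reads
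\[
\mathcal M=\mathcal M_a\oplus\mathcal M_d,\qquad
\mathcal M_a=\bigoplus_{k\geq1}M_{n_k}(\mathbb C),
\]
where there are at most countably many matrix summands and either part may be absent.

Assume that $\mathcal M_d$ is not abelian. Choose a noncentral projection $E\in\mathcal M_d$ and a faithful normal finite trace on $\mathcal M_d$. A suitable multiple of $I+E$ is then the density of a nontracial faithful normal state $\varphi$ on $\mathcal M_d$. The algebra
\[
\mathfrak A=\mathcal M_a\oplus\mathfrak A_\varphi
\]
is subdiagonal in $\mathcal M$, with diagonal $\mathcal M_a\oplus\mathbb C$. Every expectation for $\mathfrak A$ restricts on $\mathcal M_d$ to an expectation for $\mathfrak A_\varphi$. By Theorem \ref{tdiffuse}, it cannot preserve a faithful finite trace.

Assume instead that $\mathcal M_d$ is abelian, and let $\mathfrak A$ be subdiagonal in $\mathcal M$ with respect to $\Phi$. Let $Z_k$, $k\geq1$, be the units of the matrix summands, and put $Z_0=I-\sum_{k\geq1}Z_k$. By Proposition \ref{patom}(a), all these projections lie in $\mathfrak D$. So $Z_k\mathfrak A$ is subdiagonal in $Z_k\mathcal M$ with respect to the restriction of $\Phi$. For $k\geq1$, the normalized trace $\tau_k$ of $Z_k\mathcal M$ is $\Phi$-invariant by Proposition \ref{patom}(b). On the abelian algebra $Z_0\mathcal M$, let $\tau_0$ be the composition of a faithful normal positive functional with $\Phi$. Then
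\[
\tau(X)=\sum_{k\geq0}2^{-k}\tau_k(Z_kX)
\]
is a faithful normal finite trace on $\mathcal M$ with $\tau\circ\Phi=\tau$. The two cases together give our last result.

\begin{theorem}\label{tclass}
For a finite, $\sigma$-finite von Neumann algebra $\mathcal M$, the following are equivalent.

{\rm(a)} Every subdiagonal algebra of $\mathcal M$ is finite with respect to each of its expectations.

{\rm(b)} Every subdiagonal algebra of $\mathcal M$ is finite with respect to at least one of its expectations.

{\rm(c)} The diffuse part of $\mathcal M$ is abelian; that is, $\mathcal M$ is a direct sum of an abelian von Neumann algebra and full matrix algebras.
\end{theorem}

Theorem \ref{tclass} decides the question of \cite[Remark 4.1.1]{Arveson} for each finite, $\sigma$-finite von Neumann algebra.

\begin{thebibliography}{99}

\bibitem{Arveson} W. B. Arveson, \emph{Analyticity in operator algebras}, Amer. J. Math. \textbf{89} (1967), 578--642.

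\bibitem{Exel} R. Exel, \emph{Maximal subdiagonal algebras}, Amer. J. Math. \textbf{110} (1988), 775--782.

\bibitem{HL} H. Helson and D. Lowdenslager, \emph{Prediction theory and Fourier series in several variables}, Acta Math. \textbf{99} (1958), 165--202.

\bibitem{Ji1} G. Ji, \emph{Maximality and finiteness of type 1 subdiagonal algebras}, arXiv:2003.12966.

\bibitem{Ji2} G. Ji, \emph{A counterexample to Arveson's finiteness question for subdiagonal algebras}, arXiv:2611.17636.

\bibitem{JOS} G. Ji, T. Ohwada and K.-S. Saito, \emph{Certain structure of subdiagonal algebras}, J. Operator Theory \textbf{39} (1998), 309--317.

\bibitem{KT} S. Kawamura and J. Tomiyama, \emph{On subdiagonal algebras associated with flows in operator algebras}, J. Math. Soc. Japan \textbf{29} (1977), 73--90.

\bibitem{LX} L. Labuschagne and Q. Xu, \emph{An extension of Haagerup's reduction theorem with applications to subdiagonal subalgebras of general von Neumann algebras}, arXiv:2506.06674.

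\bibitem{LM} R. I. Loebl and P. S. Muhly, \emph{Analyticity and flows in von Neumann algebras}, J. Funct. Anal. \textbf{29} (1978), 214--252.

\bibitem{Maharam} D. Maharam, \emph{On homogeneous measure algebras}, Proc. Nat. Acad. Sci. U.S.A. \textbf{28} (1942), 108--111.

\bibitem{Takesaki} M. Takesaki, \emph{Theory of Operator Algebras II}, Springer, Berlin, 2003.

\bibitem{Xu} Q. Xu, \emph{On the maximality of subdiagonal algebras}, J. Operator Theory \textbf{54} (2005), 137--146.

\end{thebibliography}

\end{document}
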